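\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{thmint}{Theorem}

\newcommand\pa{\partial}
\newcommand\db{\overline{\partial}}
\newcommand\bbC{\mathbb C}
\newcommand\bbD{\mathbb D}
\newcommand\bbP{\mathbb P}
\newcommand\bbR{\mathbb R}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\tY{\widetilde Y}
\newcommand\tM{\widetilde M}
\newcommand\IC{\operatorname{IC}}
\newcommand\IH{\operatorname{IH}}
\newcommand\MA{\operatorname{MA}}
\newcommand\Capa{\operatorname{Cap}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\codim{\operatorname{codim}}
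\newcommand\val{\operatorname{val}}
\newcommand\loc{\mathrm{loc}}

\begin{document}
\title[$L^2$-cohomology of complete K\"ahler-Einstein metrics]
{$L^2$-cohomology of complete K\"ahler-Einstein metrics of finite volume on quasiprojective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a complete K\"ahler-Einstein metric on the complement of the non-klt locus of a log canonical model $Y$. We prove that its $L^2$-cohomology is the intersection cohomology of $Y$, and that zero lies outside the essential spectrum of its Hodge Laplacian in every degree. This extends Zucker's conjecture, for constant coefficients, from locally symmetric varieties to all such metrics. No model for the metric at infinity is needed. We show that the same conclusion holds on any projective variety for every K\"ahler metric whose potential is proper and has bounded gradient, and we verify this condition for the K\"ahler-Einstein metric.
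\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Hodge theory on a complete non-compact manifold is governed by the geometry at infinity, and the $L^2$-cohomology is usually computed from a model for the metric there. Two such computations stand out in complex geometry. For a metric of Poincar\'e type on the complement of a divisor with normal crossings, the $L^2$-cohomology is the cohomology of the compactification \cite{Z79}. For an arithmetic quotient of a bounded symmetric domain, it is the intersection cohomology of the Baily-Borel compactification. The second statement is Zucker's conjecture \cite{Z82}, proved by Looijenga \cite{Loo} and by Saper and Stern \cite{SS}.

This paper concerns a class of K\"ahler-Einstein metrics containing examples of both kinds. Let $(Y,\Delta)$ be a projective log canonical pair of dimension $n$, with $\Delta$ reduced (possibly zero) and $K_Y+\Delta$ ample. Let $M$ be the complement of its non-klt locus, and suppose that $M$ is smooth. Berman and Guenancia \cite{BG} constructed a K\"ahler-Einstein metric of finite volume on $M$. When $Y$ is smooth and $\Delta$ has simple normal crossings, this is the complete metric of Kobayashi \cite{Kob} and Tian and Yau \cite{TY}. Its asymptotics were studied by Schumacher \cite{Sch} and, with a view to spectral theory, by Rochon and Zhang \cite{RZ}. When $M$ is the quotient of a bounded symmetric domain by a neat arithmetic group, $Y$ is the Baily-Borel compactification \cite{Mum} and the metric is the Bergman metric. The setting also contains the manifolds $\overline X\setminus\overline D$ of \cite{TY} with $K_{\overline X}+\overline D$ semiample, big and ample modulo $\overline D$, the variety $Y$ being the log canonical model. We refer to \cite{DFS}, \cite{FS} for results on completeness.

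A model for the metric at infinity is available only for special singularities. Our main result determines the $L^2$-cohomology without one.

\begin{thmint}\label{A}
Let $Y$ and $M$ be as above, and let $\omega$ be a complete K\"ahler metric on $M$ with $\Ric(\omega)=-\omega$. Then zero is not in the essential spectrum of the Hodge Laplacian in any degree, and
\[
H^k_{(2)}(M,\omega)\cong \IH^k(Y;\bbC)\quad\text{for all } k.
\]
\end{thmint}

In particular, the space of $L^2$ harmonic $k$-forms has finite dimension, and this dimension is a topological invariant of $Y$. For locally symmetric varieties, we obtain a new proof of Zucker's conjecture with constant coefficients. We do not treat other coefficients, and our statement is about global cohomology rather than complexes of sheaves.

Theorem~\ref{A} is the combination of two results. The first makes no use of the Einstein equation and allows arbitrary singularities. We write $dd^c=\sqrt{-1}\pa\db$.

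\begin{thmint}\label{B}
Let $Y\subset\bbP^N$ be a projective variety, $\theta$ a positive multiple of the Fubini-Study form, and $M$ a dense Zariski open subset of the regular locus. Let $\phi\in C^\infty(M)$ tend to $-\infty$ at $Y\setminus M$, and suppose that for some $c>0$,
\[
\omega=\theta+dd^c\phi\ge c(\theta+d\phi\wedge d^c\phi).
\]
Then zero is not in the essential spectrum of the Hodge Laplacian of $\omega$, and $H^k_{(2)}(M,\omega)\cong\IH^k(Y;\bbC)$ for all $k$.
\end{thmint}

For instance, if sections $g_i$ of $\mathcal O(m)$ cut out the singular locus, one can take $\phi=-\log(R-\log\sum|g_i|^2)$ with $R$ large. Thus the regular locus of every projective variety carries a complete K\"ahler metric whose $L^2$-cohomology is the intersection cohomology. For isolated singularities, this is a theorem of Saper \cite{Sap}. Metrics of Saper's type were constructed in general by Grant and Milman \cite{GM}, but to our knowledge their $L^2$-cohomology had not been computed. The corresponding problem for the incomplete metric $\theta$, raised in \cite{CGM}, is not addressed here.

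The second result verifies the hypothesis of Theorem~\ref{B}.

\begin{thmint}\label{C}
The metric $\omega$ of Theorem~\ref{A} is of the form $\theta+dd^c\phi$ with $\phi$ as in Theorem~\ref{B}.
\end{thmint}

Its proof passes through a two-sided estimate for $\phi$, Theorem~\ref{pot} below. Earlier lower bounds for $\phi$ are due to Di Nezza, Guedj and Guenancia \cite{DGG}, Datar, Fu and Song \cite{DFS} and Tang \cite{Tang}.

Our strategy for Theorem~\ref{B} is to pass to a branched cover of $Y$ contained in a product of curves, and then to its preimage in the polydisc. There the metric has a global potential with bounded gradient. By the estimate of Donnelly and Fefferman \cite{DF} and Gromov \cite{Gro}, harmonic forms occur only in the middle degree, and we compute their von Neumann dimension. Since it does not depend on the metric, harmonic forms cannot escape to infinity when the metric varies. An integral formula, in the spirit of \cite{Tay} and \cite{And}, localizes this fact and brings it back to $Y$. This reduces the problem to one explicit metric; comparing $L^2$-cohomologies through limits of metrics is an idea of Ohsawa \cite{Ohs}. For that metric, we embed intersection cohomology in $L^2$-cohomology and bound the Euler characteristic of the cokernel. An inequality of Castelnuovo-de Franchis type then forces the cokernel to vanish.

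The paper has two independent parts. In \S~\ref{s1} we introduce the metrics and the covers, and \S~\ref{s2} contains the weighted estimates. These are applied to the intersection complex in \S~\ref{s3} and to von Neumann dimensions in \S~\ref{s4}. The localization is carried out in \S~\ref{s5}, and Theorem~\ref{B} is proved in \S~\ref{s6}. We bound the K\"ahler-Einstein potential from below in \S~\ref{s7} and from above in \S~\ref{s8}, and deduce Theorems~\ref{C} and \ref{A} in \S~\ref{s9}.

\numberwithin{equation}{section}

\section{Admissible metrics on quasiprojective manifolds}\label{s1}

Until the end of \S~\ref{s6}, $Y$ is a reduced projective variety of pure dimension $n\ge1$, possibly reducible. The form $\theta$ is the restriction of a K\"ahler form on an ambient projective manifold, in a multiple of an ample class. The letters $c,C$ denote positive constants that may change from line to line.

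\begin{definition}\label{adm}
A smooth function $\phi$ on a dense Zariski open set $M\subset Y_{\mathrm{reg}}$ is \textbf{admissible} if it tends to $-\infty$ at $Y\setminus M$ and, for some $c\in(0,1]$,
\begin{equation}\label{e.adm}
\omega=\theta+dd^c\phi\ge c(\theta+d\phi\wedge d^c\phi).
\end{equation}
The metric $\omega$ is then also called admissible. Admissible metrics $\omega_j$ \textbf{converge} to an admissible metric $\omega$ if $c$ can be chosen independent of $j$ and $\omega_j\to\omega$ in $C^\infty_\loc(M_0)$, where $M_0$ is a dense Zariski open set contained in all the domains.
\end{definition}

The class of admissible metrics is unchanged if $\theta$ is replaced by a cohomologous ambient K\"ahler form. We may therefore assume, when convenient, that $Y\subset\bbP^N$ and that $\theta$ is a multiple of the Fubini-Study form.

An admissible metric is complete, since $-\phi$ is an exhaustion with bounded gradient. Its $L^2$-cohomology $H^*_{(2)}$ is the cohomology of the complex of forms $u$ with $u,du\in L^2$, and depends only on the quasi-isometry class. The operator $D=d+d^*$ is essentially self-adjoint on $C_c^\infty(M)$. The same is true on $C^\infty_c(M_0)$, because a proper analytic subset of $M$ admits cut-off functions with small gradient in $L^2_\loc$. So if $\omega_j$ converges to $\omega$, and we identify the $L^2$ spaces by the natural unitary bundle maps over $M_0$, then
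\begin{equation}\label{e.strong}
f(D_j)\to f(D)\ \text{strongly, for all } f\in C_0(\bbR).
\end{equation}
This also holds on covering spaces.

\begin{lemma}\label{glue}
If $\omega$ and $\omega'$ are admissible, then $\omega$ is the limit of admissible metrics which have the same domain as $\omega'$ and are quasi-isometric to it.
\end{lemma}
\begin{proof}
For fixed $c$, the set of functions satisfying \eqref{e.adm} is convex, contains the constants and is stable under regularized maxima. Let $\phi,\phi'$ be the potentials, with domains $M,M'$. Let $\phi_j$ be a regularized maximum of
\[
(1-\epsilon_j)\phi+\epsilon_j\phi'\quad\text{and}\quad \tfrac12\epsilon_j\phi'-C_j,
\]
where $\epsilon_j\to0$ and $C_j\to\infty$. The first function minus the second tends to $-\infty$ at $Y\setminus(M\cap M')$. Hence $\phi_j$ equals the second outside a compact subset of $M\cap M'$. It extends to an admissible function on $M'$, whose metric is quasi-isometric to $\omega'$. On a given compact subset of $M\cap M'$, it equals the first function for $j$ large.
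\end{proof}

We next fix a model, of the type used in \cite{Sap}. Let $Z\subset Y$ be the support of an ample Cartier divisor containing the singular locus, and put $M_0=Y\setminus Z$. Let $\pi:X\to Y$ be a resolution by blow-ups over $Z$, such that $E=\pi^{-1}(Z)=\bigcup E_i$ has simple normal crossings. Put $t_i=-\log|\sigma_i|^2\ge1$, where $\sigma_i$ defines $E_i$, and $\tau=\sum t_i$.

Some combination of the $E_i$ with all coefficients negative is $\pi$-ample, and this is an open condition. So there are positive functions $\tau_l=\sum_ia_{li}t_i+(\text{smooth})$, $1\le l\le r$, with $a_{li}>0$ and with the rank of $(a_{li})$ equal to the number of components of $E$, such that $\beta_l=C\theta-dd^c\tau_l$ extends to a K\"ahler form on $X$. For $\phi_R=-\sum_l\log(\tau_l+R)$, we have
\begin{equation}\label{e.model}
dd^c\phi_R=\sum_l\left(\frac{\beta_l-C\theta}{\tau_l+R}+\frac{d\tau_l\wedge d^c\tau_l}{(\tau_l+R)^2}\right).
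\end{equation}
Thus $\phi_R$ is admissible for $R$ large, and we call its metric $\omega$ a \textbf{model metric}. If a finite group acts on $(Y,Z,\theta)$, an equivariant resolution and an invariant family $(\tau_l)$ give an invariant model metric. By \eqref{e.model},
\begin{equation}\label{e.b}
c\,\tau^{-2}g_b\le\omega\le Cg_b,\qquad g_b=\beta_1+\sum_i dt_i\wedge d^ct_i.
\end{equation}
Here $g_b$ is a $b$-metric on the manifold with corners $\widehat X$ obtained by the real blow-up of the $E_i$, as in \cite[\S~1]{RZ}. In other words, it is cylindrical in the variables $t_i$. Moreover, $e^{-\phi_R}$ is comparable to $\tau^r$.

Finally, we introduce the covers. Suppose $Y\subset\bbP^N$, and let $\Sigma$ be a hyperelliptic curve of genus $2N$. Let
\[
p:B=\Sigma^N\to(\bbP^1)^N\to\operatorname{Sym}^N\bbP^1\cong\bbP^N
\]
be the natural Galois cover, and $G$ its group. We choose the last isomorphism so that the branch divisor contains no component of $Y$. We can also arrange that it avoids any given point of $Y$.

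Put $Y'=p^{-1}(Y)$. Let $\theta_B=\theta_1+\dots+\theta_N$ be the product of the hyperbolic metrics, scaled to be cohomologous to $p^*\theta$. Admissibility on $Y'$ refers to $\theta_B$. The group $\Gamma=\pi_1(B)$ acts on the polydisc $\bbD^N$, and we denote by $\tY\subset\bbD^N$ the preimage of $Y'$. On $\bbD^N$ we have $\theta_B=dd^c\Phi$, where $\Phi$ is a multiple of $-\sum\log(1-|z_i|^2)$ and has bounded gradient.

\section{Weighted estimates for the model metric}\label{s2}

Let $\omega=\theta+dd^c\phi$ be a model metric. We consider a manifold $\cX$ with a function $\Phi$, in one of two cases.
\begin{itemize}
\item[(I)] $\cX=M_0\cap\{\rho<0\}$, where $\rho$ is a smooth strictly plurisubharmonic (psh) function on an open subset of an affine chart, $\{\rho\le0\}$ is compact, and $\Phi=|z|^2-\log(-\rho)$.
\item[(II)] $\omega$ is a model metric on $Y'$, $\cX\subset\tY$ is the preimage of its domain, $\theta=\theta_B$, and $\Phi$ is as in \S~\ref{s1}.
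\end{itemize}
In both cases $dd^c\Phi\ge c(\theta+d\Phi\wedge d^c\Phi)$, and $g=\omega+dd^c\Phi$ is complete. In case (II), $g$ is quasi-isometric to $\omega$. We write $L^2(\psi)$ for the space of forms with $\int|u|_g^2e^{-\psi}dV_g<\infty$.

\begin{lemma}\label{solve}
Given $a,A\ge0$, there are $\epsilon,C>0$ with the following property. Let $\psi=a\phi+A\Phi+h$, where $h$ is Lipschitz with $|dh|_g\le\epsilon$. Then every closed form $f\in L^2(\psi)$ of degree greater than $n$ equals $dw$, with $\|w\|\le C\|f\|$ in $L^2(\psi)$.
\end{lemma}
\begin{proof}
Consider first a complete metric $g'=dd^c\psi'$ with $|d\psi'|_{g'}\le b$, and the weight $e^{-\psi'}$. With $\pa'=\pa-\pa\psi'\wedge$, the Akizuki-Nakano identity for a form of pure type and degree $k$ reads
\[
\|\db u\|^2+\|\db^*u\|^2=\|\pa'u\|^2+\|\pa'^*u\|^2+(k-n)\|u\|^2.
\]
Hence a $\db$-closed form $f$ of pure type and degree $k>n$ equals $\db w$, with $\db^*w=0$ and $\|w\|\le\|f\|$. As $w$ has degree at least $n$, the same identity gives $\|\pa'w\|\le\|f\|$, so $\|\pa w\|\le(1+b)\|f\|$. If $f$ is $d$-closed, we apply this to its component of lowest holomorphic degree, subtract $dw$ and repeat. Thus $d$ can be solved in all degrees greater than $n$, with a constant depending only on $n$ and $b$.

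By completeness, this is equivalent to an estimate $\|u\|\le C(\|du\|+\|d^*u\|)$ for compactly supported forms in these degrees. Such an estimate survives if $\psi'$ is changed by a function whose gradient is small in terms of $n$ and $b$.

Now take $\psi'=(a+\eta)\phi_R+(A+\eta)\Phi$ with $0<\eta<1$. By \eqref{e.model}, if $R$ is large in terms of $\eta$, then $g'$ is quasi-isometric to $g$ and
\[
g'\ge c(a+\eta)\,d\phi_R\wedge d^c\phi_R+c(A+\eta)\,d\Phi\wedge d^c\Phi,
\]
with $c$ independent of $\eta$ and $R$. So $b$ is bounded independently of $\eta$, while $|d(\eta\phi_R+\eta\Phi)|_{g'}\le C\sqrt\eta$. Since $\phi-\phi_R$ is bounded, it suffices to fix $\eta$ small, then $R$ large, then $\epsilon$ small.
\end{proof}

\begin{lemma}\label{dense}
For all $a,A\ge0$, the closed $n$-forms of $L^2(a\phi+A\Phi)$ are dense among the closed $n$-forms of $L^2(A\Phi)$.
\end{lemma}
\begin{proof}
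Let $\alpha\in L^2(a\phi+A\Phi)$ be a closed $n$-form. Let $\chi_T$ be a function of $\phi+T$ which equals $0$ for $\phi\le-T$ and $1$ for $\phi\ge1-T$. Solve $dw_T=d\chi_T\wedge\alpha$ by Lemma~\ref{solve}, with $h=\epsilon'\min(\phi+T,0)$ and $\epsilon'>0$ small.

Since $h\le0$, and $h=0$ on the support of $d\chi_T$, we have $w_T\to0$ in $L^2(a\phi+A\Phi)$ as $T\to\infty$. The closed forms $\chi_T\alpha-w_T$ therefore converge to $\alpha$, and they lie in $L^2((a+\epsilon')\phi+A\Phi)$. The estimate of Lemma~\ref{solve} at $a$ covers nearby values of $a$, so $\epsilon'$ can be chosen uniform on bounded intervals. Finitely many steps give the result.
\end{proof}

\begin{lemma}\label{collar}
Let $a$ be large. In case \textup{(II)}, every closed form $\alpha\in L^2(a\phi)$ can be written as $\alpha'+d\beta$, where $\alpha'$ and $\beta$ are square integrable for $\omega$ and $\alpha'$ vanishes over a neighborhood of $Z$. In case \textup{(I)}, the same holds for closed $\alpha\in L^2(a\phi+A\Phi)$ over a neighborhood of any given compact subset of $\{\rho<0\}$.
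\end{lemma}
\begin{proof}
By \eqref{e.b}, $\tau^m\alpha$ is square integrable for $g_b$, with $m$ as large as we wish. Take a collar $H\times[T,\infty]_t$ of a boundary hypersurface $H$ of $\widehat X$, where $e^{-t}$ is a boundary defining function. There $g_b$ is quasi-isometric to a product metric. The translations $F_s(x,t)=(x,t+s)$ satisfy $\tau\circ F_s\ge c(\tau+s)$. So
\[
\beta=-\int_0^\infty F_s^*(\iota_{\pa_t}\alpha)\,ds
\]
satisfies $d\beta=\alpha$, and Minkowski's inequality gives $\|\tau^{m-2}\beta\|_{g_b}\le C\|\tau^m\alpha\|_{g_b}$.

If $\chi$ is a cut-off function for the collar, then $\alpha-d(\chi\beta)$ vanishes near $H$. If $\alpha$ vanishes near another boundary hypersurface, so does $\beta$. We can thus treat the hypersurfaces one after the other. In case (II) we use the lifted collars. In case (I) we take the collars so thin that the translations move the image of a point in $Y$ by a very small distance.
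\end{proof}

\section{Comparison with the intersection complex}\label{s3}

Let $\omega$ be a model metric and $\iota:M_0\to Y$ the inclusion. Let $\cL$ be the complex of sheaves on $Y$ whose sections over $U$ are the forms $u$ on $U\cap M_0$ with $u,du$ square integrable over compact subsets of $U$. These sheaves are fine, since $\theta\le C\omega$, so $H^*(Y,\cL)=H^*_{(2)}(M_0,\omega)$. Forgetting the growth condition gives a morphism $\cL\to R\iota_*\bbC$.

\begin{lemma}\label{stein}
Let $U$ be the intersection of $Y$ with a Stein open subset of an affine chart. Then $H^k_c(U,\cL)=0$ for $k<n$, and $H^n_c(U,\cL)\to H^n_c(U,R\iota_*\bbC)$ is injective.
\end{lemma}
\begin{proof}
Let $u$ be a closed section of $\cL$ of degree $k\le n$ with compact support in $U$. If $k=n$, assume that $u=dv$, where $v$ is locally square integrable on $M_0$ and supported over a compact subset of $U$. Choose $\rho$ as in case (I), with $\{\rho\le0\}\cap Y\subset U$ and $\rho<0$ on these supports. Fix $A$ large.

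We claim that $\int u\wedge\alpha=0$ for all closed $\alpha\in L^2(A\Phi)$ of degree $2n-k$. If $k<n$, this follows from Lemma~\ref{solve} and Stokes' theorem on a complete manifold. If $k=n$, Lemmas~\ref{dense} and \ref{collar} reduce us to the case where $\alpha$ vanishes near $Z$ over the support of $v$. Then $\int dv\wedge\alpha=0$.

By Lemma~\ref{solve}, a test form $\beta$ of degree $2n-k$ is the sum of a closed form and a form of norm at most $C\|d\beta\|$ in $L^2(A\Phi)$. Hence $|\int u\wedge\beta|\le C\|d\beta\|$. By duality, $u=dw$ on $\cX$ with $w\in L^2(-A\Phi)$. Since $\omega\le g\le C\rho^{-2}\omega$ and $A$ is large, $w/\rho$ is square integrable for $\omega$. The extension of $w$ by zero is then a compactly supported section of $\cL$ with differential $u$.
\end{proof}

We normalize the intersection complex $\IC$ so that it restricts to $\bbC$ on $M_0$.

\begin{proposition}\label{embed}
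The canonical morphism $\IC\to R\iota_*\bbC$ factors through a unique morphism $\IC\to\cL$ in the derived category. The induced map $\IH^*(Y)\to H^*_{(2)}(M_0,\omega)$ is injective.
\end{proposition}
\begin{proof}
Let $Q$ be the cone of $\cL\to R\iota_*\bbC$, which is supported on $Z$. As $\iota$ is affine, $R\iota_*\bbC[n]$ is perverse. So $H^k_c(U,R\iota_*\bbC)=0$ for $k<n$ and $U$ as in Lemma~\ref{stein}, by the vanishing theorem for perverse sheaves on Stein manifolds \cite[\S~10.3]{KS}. With that lemma, this gives $H^k_c(U,Q)=0$ for $k\le n-1$.

Let $F$ be a compact set with a basis of ambient Stein neighborhoods. Then $R\Gamma_F(Q)$ is the homotopy limit of the complexes $R\Gamma_c(U,Q)$ over these neighborhoods. Hence $H^k_F(Q)=0$ for $k\le n-1$.

Choose a Whitney stratification of $Y$ with open part $M_0$. Let $i_S:S\to Y$ be a stratum of dimension $e$ contained in $Z$. In ambient local coordinates, $S=\bbC^e\times\{0\}$. The preceding paragraph applies to $F_1\times\dots\times F_e\times\{0\}$, where each $F_i$ is a small closed disc or its boundary circle. An open disc is the complement of the circle in the closed disc. By the long exact sequence of local cohomology, replacing one factor by an open disc costs one degree in the vanishing range. Thus $H^k(W,i_S^!Q)=0$ for every small open polydisc $W\subset S$ and $k\le n-1-e$. This means that $i_S^!Q$ is concentrated in degrees at least $n-e$.

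On the other hand, $i_S^*\IC$ is concentrated in degrees at most $n-e-1$. Since $\IC$ is an iterated extension of $\iota_!\bbC$ and the complexes $i_{S!}i_S^*\IC$, we get $\operatorname{Hom}(\IC,Q[m])=0$ for $m\le0$. This proves existence and uniqueness.

By Stokes' theorem, the pairing $\int u\wedge v$ defines a morphism from $\cL$ to its Verdier dual $\mathbf D\cL$, shifted by $-2n$. The composite
\[
\IC\to\cL\to\mathbf D\cL[-2n]\to\mathbf D\IC[-2n]\cong\IC
\]
is the identity on $M_0$, hence is the identity. Injectivity follows.
\end{proof}

\section{Harmonic forms over the polydisc}\label{s4}

Fix a nested sequence of normal subgroups of finite index in $\pi_1(\Sigma)$ with trivial intersection. Let $\Gamma_i\subset\Gamma$ be their $N$-th powers, $d_i=[\Gamma:\Gamma_i]$ and $Y_i=\tY/\Gamma_i$.

Lift an admissible metric on $Y'$ to $\tY$. Let $\cH$ be the kernel of $D$ there and $P$ the orthogonal projection onto it. Let $\mathcal F$ be the part of $\tY$ over a relatively compact fundamental domain in $\bbD^N$. The von Neumann dimension of $\cH$ is the squared Hilbert-Schmidt norm $\dim_\Gamma\cH=\|1_{\mathcal F}P\|^2_{\mathrm{HS}}$. It is a quasi-isometry invariant \cite{Lu02}.

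\begin{proposition}\label{gamma}
The space $\cH$ consists of $n$-forms, and the non-zero spectrum of $D$ lies outside an interval $(-c_1,c_1)$ depending only on the constant in \eqref{e.adm}. The number $\delta=\dim_\Gamma\cH$ is finite and independent of the admissible metric, and
\[
\delta\le\liminf_i d_i^{-1}\dim\IH^n(Y_i).
\]
\end{proposition}
\begin{proof}
The lifted metric is complete and equals $dd^c(\Phi+\phi)$, where $\Phi+\phi$ has bounded gradient. The first assertion is then \cite[Theorem~1.4.A]{Gro}.

If $\omega_j$ converges to $\omega$, the uniform gap and \eqref{e.strong} show that $P_j\to P$ strongly. By Fatou's lemma, $\dim_\Gamma\cH\le\liminf\dim_\Gamma\cH_j$. Lemma~\ref{glue}, applied in both directions, shows that $\delta$ is independent of the metric.

We compute $\delta$ for a model metric. Let $M_c$ be the compact manifold with boundary obtained by removing a collar of infinity from its domain. Let $\tM_c\subset\tY$ and $M_{c,i}\subset Y_i$ be its preimages. Consider the maps of reduced $L^2$-cohomology
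\[
\overline H^n_{(2)}(\tM_c,\pa\tM_c)\to\cH\to\overline H^n_{(2)}(\tM_c).
\]
The image of the first map does not depend on the collar, so it is dense by Lemmas~\ref{dense} and \ref{collar}. The second map is its transpose under Poincar\'e duality, so it is injective. Hence $\delta$ is the von Neumann rank of the composite.

By the $L^2$ de Rham theorem \cite{Lu02}, the composite can be computed from a triangulation of $M_c$. The rank of the map induced on $H^n$ by a chain map $f:A\to A'$ is
\[
\operatorname{rk}\begin{pmatrix}d_A^n&0\\ f&d_{A'}^{n-1}\end{pmatrix}-\operatorname{rk}d_A^n-\operatorname{rk}d_{A'}^{n-1},
\]
for ordinary and for von Neumann rank alike. L\"uck's approximation theorem \cite{Lu94} says that the von Neumann rank of a matrix over $\mathbb Z\Gamma$ is the limit of the ranks of its reductions modulo $\Gamma_i$, divided by $d_i$. Thus $\delta$ is finite and
\[
\delta=\lim_i d_i^{-1}\operatorname{rk}\big(H^n(M_{c,i},\pa M_{c,i})\to H^n(M_{c,i})\big).
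\]
The maps on the right factor through $\IH^n(Y_i)$.
\end{proof}

\begin{lemma}\label{tightup}
Let $\omega_j$ converge to $\omega$ on $Y'$, and let $\tM_0\subset\tY$ be the preimage of the set $M_0$ of Definition~\ref{adm}. Let $u_j$ be forms on $\tY$ with values in arbitrary Hermitian vector spaces, bounded in $L^2(\omega_j)$ and tending to zero in $L^2_\loc(\tM_0)$. Then
\begin{itemize}
\item[(i)] $f(D_j)u_j\to0$ in $L^2_\loc(\tM_0)$ for every $f\in C_0(\bbR)$;
\item[(ii)] $P_ju_j\to0$ in $L^2$ over every compact subset of $\bbD^N$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), we may assume that $f$ has compact support. For scalar forms, $f(D_j)u_j$ tends weakly to zero by \eqref{e.strong}. It is bounded in $H^1_\loc$ by ellipticity, so it tends to zero in $L^2_\loc$. Equivalently, $\|1_Kf(D_j)1_{\tM_0\setminus K_j}\|\to0$ for every compact $K\subset\tM_0$ and every exhaustion $K_j$. This statement about operator norms applies to vector-valued forms as well.

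For (ii), recall that $\|1_{\mathcal F}P_j\|^2_{\mathrm{HS}}=\delta=\|1_{\mathcal F}P\|^2_{\mathrm{HS}}<\infty$. Fatou's lemma on $\mathcal F\cap K$ then gives
\[
\limsup_j\|1_{\mathcal F\setminus K}P_j\|_{\mathrm{HS}}\le\|1_{\mathcal F\setminus K}P\|_{\mathrm{HS}},
\]
which is arbitrarily small for $K$ large. On $K$ we use (i). The same argument applies to each translate of $\mathcal F$.
\end{proof}

\section{Compactness at infinity}\label{s5}

We now return to an arbitrary $Y$.

\begin{theorem}\label{tight}
Let admissible metrics $\omega_j$ converge to $\omega$, and let $V_j$ be unitary local systems on $Y$ of arbitrary finite rank. Let $u_j$ be $V_j$-valued forms which are bounded in $L^2(\omega_j)$, with $\|D_ju_j\|\to0$. If $u_j\to0$ in $L^2_\loc(M_0)$, then $\|u_j\|\to0$.
\end{theorem}
\begin{proof}
For $U\subset Y$ open, let $\cK(U)$ consist of the sequences $(f_j)$ of $V_j$-valued forms such that $f_j$ and $\db f_j$ are bounded in $L^2(\omega_j)$ over compact subsets of $U$ and tend to zero in $L^2_\loc(U\cap M_0)$. Let $\cN(U)$ consist of those for which $f_j$ and $\db f_j$ tend to zero in $L^2(\omega_j)$ over compact subsets of $U$. These are complexes of fine sheaves under $\db$.

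We will show that $\cK/\cN$ is locally exact. Then $\cK(Y)/\cN(Y)$ is exact. By the K\"ahler identities, $\|\db u_j\|$ and $\|\db^*u_j\|$ tend to zero. So $u_j=\db w_j+o(1)$ with $w_j$ bounded, and
\[
\|u_j\|^2=\langle\db^*u_j,w_j\rangle+o(1)\to0.
\]

\medskip\noindent\textbf{Step 1:} A contraction over the polydisc.

Fix $y\in Y$, and choose $p$ \'etale over $y$. Let $s$ be a section on $\bbP^N$ defining the branch divisor, and put $\chi=-\log(R-\log|s|^2)$ with $R$ large. The metrics
\[
\omega_j'=\tfrac12(p^*\omega_j+\theta_B+dd^cp^*\chi)
\]
are admissible on $Y'$ and converge to an admissible metric. Choose the coordinates $z$ on $\bbD^N$ so that $0$ lies over $y$. For $\epsilon$ small, $\tY\cap\{|z|<5\epsilon\}$ is identified with a neighborhood of $y$ in $Y$. On it, the $V_j$ are trivial and $\omega_j'$ is uniformly equivalent to $\omega_j$.

Let $\mathcal C$ be the complex of sequences on $\tY$ which, together with their images under $\db$, are bounded in $L^2(\omega_j')$ and tend to zero in $L^2_\loc(\tM_0)$. We take it modulo the sequences which, together with their images under $\db$, tend to zero over compact subsets of $\bbD^N$. By Proposition~\ref{gamma},
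\[
1=\db h_j+h_j\db+P_j,\qquad h_j=2\db^*D_j^{-2}(1-P_j),
\]
and $h_j$, $P_j$ are components of operators $f(D_j)$ with $f\in C_0(\bbR)$ independent of $j$.

These operators preserve the first class of sequences, by Lemma~\ref{tightup}(i). They preserve the second by finite propagation speed: $f$ is a uniform limit of functions with compactly supported Fourier transform, and $\theta_B\le C\omega_j'$. By Lemma~\ref{tightup}(ii), $(P_j)$ induces zero on $\mathcal C$. Thus $h=(h_j)$ satisfies $\db h+h\db=1$ on $\mathcal C$.

\medskip\noindent\textbf{Step 2:} Localization.

Introduce a parameter $a\in\bbC^N$ and anticommuting symbols $e_1,\dots,e_N$. We work with smooth families in $a$ of sequences as above, tensored with the exterior algebra on the $e_i$ and $d\bar a_i$. Let $\kappa$ be the contraction with $\sum(z_i-a_i)\pa/\pa e_i$. Put $\nabla=\db+\kappa$, where $\db$ now acts in both $z$ and $a$, so that $\nabla^2=0$.

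The bounded holomorphic functions $z_i$ act on $\mathcal C$. The operator $[\nabla,h]=1+[\kappa,h]$ commutes with $\nabla$. It is invertible, because $[\kappa,h]$ lowers the degree in $e$. Hence $H=h(1+[\kappa,h])^{-1}$ satisfies $[\nabla,H]=1$, and it is polynomial in $a$.

Away from $z=a$, put
\[
s_0=|z-a|^{-2}\sum\overline{(z_i-a_i)}\,e_i,\qquad b=s_0(1+\db s_0)^{-1},
\]
so that $\nabla b=1$. Let $\chi_0(z-a)$ be a cut-off function, equal to $1$ near $z=a$ and supported in $|z-a|<\epsilon$. Then $\sigma=\chi_0+\db\chi_0\wedge b$ is smooth and $\nabla$-closed. Let $\int_a$ denote the integral in $a$ of the coefficient of $e_1\cdots e_N\,d\bar a_1\cdots d\bar a_N$. By the Bochner-Martinelli formula, $\int_a\sigma$ is a non-zero constant.

Let $f$ be a closed section of $\cK/\cN$ over $|z|<5\epsilon$. For $|a|<3\epsilon$, the family $F=\sigma\wedge f$ extends by zero to $\tY$ and is $\nabla$-closed. So $F=\nabla F_1$ with $F_1=HF$.

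Now restrict to $|z|<\epsilon$. Let $\chi_1(a)$ equal $1$ for $|a|\le2\epsilon$ and be supported in $|a|<3\epsilon$. Then $F=\chi_1F$. The form $\db\chi_1\wedge F_1$ is closed and supported away from $z=a$, so
\[
F=\nabla\big(\chi_1F_1-b\wedge\db\chi_1\wedge F_1\big).
\]
The form in parentheses has compact support in $a$. The operation $\int_a$ kills the image of $\kappa$ and of $\db$ in $a$. It preserves $\cK$ and $\cN$ by dominated convergence. Applying it, we find that $f$ is $\db$-exact over $|z|<\epsilon$.
\end{proof}

\begin{corollary}\label{fred}
For an admissible metric, there are a compact set $K\subset M$ and a constant $C$ such that
\begin{equation}\label{e.fred}
\|u\|\le C(\|Du\|+\|1_Ku\|)
\end{equation}
for forms with values in any unitary local system on $Y$. In particular, $D$ is Fredholm. Moreover, $\dim H^k_{(2)}$ is the same for all admissible metrics on $Y$.
\end{corollary}
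\begin{proof}
If \eqref{e.fred} failed, we would contradict Theorem~\ref{tight} for a constant sequence of metrics. By Rellich's lemma, \eqref{e.fred} implies that $D$ is Fredholm. Thus $H^*_{(2)}$ is the space of $L^2$ harmonic forms.

Given $\omega$ and $\omega'$, take $\omega_j$ as in Lemma~\ref{glue}. The space of $L^2$ harmonic $k$-forms for $\omega_j$ has dimension $\dim H^k_{(2)}(\omega')$. Along a subsequence, orthonormal bases of these spaces converge on compact subsets of $M_0$. The limits are in the kernel of $D$ for $\omega$, since $C_c^\infty(M_0)$ is a core. They are linearly independent by Theorem~\ref{tight}. So $\dim H^k_{(2)}(\omega)\ge\dim H^k_{(2)}(\omega')$, and we conclude by symmetry.
\end{proof}

\section{The $L^2$-cohomology of admissible metrics}\label{s6}

Fix a $G$-invariant model metric $\omega'$ on $Y'$, whose domain $M'$ is the preimage of a Zariski open subset of $Y$ disjoint from the branch divisor. Its lift to $Y_i$ is a model metric, with domain $M_i$. Write $b_k(M_i)$ for the dimension of its $L^2$-cohomology in degree $k$. By Proposition~\ref{embed} and Corollary~\ref{fred},
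\[
V=H^*_{(2)}(M',\omega')/\IH^*(Y')
\]
is a finite-dimensional graded module over $H^*(B)$. We write $\chi$ for the Euler characteristic.

\begin{lemma}\label{chi1}
We have $(-1)^n\chi(V)\le0$.
\end{lemma}
\begin{proof}
The $L^2$-cohomology of $M_i$ is that of $M'$ with coefficients in an exterior tensor product of unitary local systems on the $N$ curves. The space of representations of $\pi_1(\Sigma)$ in $U(m)$ is connected \cite{HL}. Varying the representation changes $D$ continuously by bounded operators, and $D$ stays Fredholm by Corollary~\ref{fred}. So its index from even to odd forms is constant, and
\begin{equation}\label{e.mult}
\chi(H^*_{(2)}(M_i))=d_i\,\chi(H^*_{(2)}(M')).
\end{equation}
The same multiplicativity holds for intersection cohomology, since $\IC$ is constructible and $Y_i\to Y'$ is \'etale.

Apply \eqref{e.fred} to a harmonic form on $M_i$, multiplied by a cut-off function which vanishes on $K$ and has small gradient. This gives, for each $\epsilon>0$, a compact set $K_\epsilon\subset M'$ such that every $L^2$ harmonic form on every $M_i$ has a fraction at least $1-\epsilon$ of its squared norm over $K_\epsilon$. Hence, for even $f$ with $f(0)=1$,
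\[
(1-\epsilon)b_k(M_i)\le\|1_{K_\epsilon}f(D)\|^2_{\mathrm{HS}},
\]
the operator acting on $k$-forms on $M_i$.

Suppose $\widehat f$ is smooth with compact support. For $i$ large, finite propagation speed shows that the right side is $d_i$ times the corresponding quantity over a fundamental domain in $\tY$. Replace $f(x)$ by $f(tx)$, let $t\to\infty$, and then let $\epsilon\to0$. This is Kazhdan's argument, and by Proposition~\ref{gamma} it gives
\[
b_k(M_i)=o(d_i)\quad(k\ne n),\qquad \limsup d_i^{-1}b_n(M_i)\le\delta.
\]
By Proposition~\ref{embed}, also $\dim\IH^k(Y_i)=o(d_i)$ for $k\ne n$. With \eqref{e.mult} and Proposition~\ref{gamma}, we obtain
\[
(-1)^n\chi(H^*_{(2)}(M'))\le\delta\le(-1)^n\chi(\IH^*(Y')).\qedhere
\]
\end{proof}

\begin{lemma}\label{chi2}
If $V\ne0$, then $(-1)^n\chi(V)>0$.
\end{lemma}
\begin{proof}
The hard Lefschetz theorem holds for $\omega'$ acting on $L^2$ harmonic forms. Since $\omega'-\theta_B$ is the differential of a bounded form, it holds for $\theta_B$ acting on $H^*_{(2)}(M')$. It holds on $\IH^*(Y')$ by \cite{BBD}, hence on $V$. In particular, $\dim V^{n-k}=\dim V^{n+k}$.

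Let $k<n$. Since $\theta_1+\dots+\theta_N$ is injective on $V^k$, some $\theta_i$ is injective on a subspace $W\subset V^k$ with $\dim W\ge N^{-1}\dim V^k$. Let $(\alpha_l)$ be a basis of $H^1$ of the $i$-th curve, and $(\alpha_l^*)$ the basis with $\alpha_m^*\alpha_l=\delta_{ml}\theta_i$. If $\sum\alpha_lw_l=0$ with $w_l\in W$, multiplying by $\alpha_m^*$ gives $\theta_iw_m=0$, so $w_m=0$. Thus $H^1(\Sigma)\otimes W$ injects into $V^{k+1}$.

As $\Sigma$ has genus $2N$, we get $\dim V^{k+1}\ge4\dim V^k$. Therefore $\sum_{k\ne n}\dim V^k\le\frac23\dim V^n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By the two lemmas, $\IH^*(Y')\to H^*_{(2)}(M',\omega')$ is an isomorphism. It is $G$-equivariant by the uniqueness in Proposition~\ref{embed}. Taking invariants gives
\[
\IH^*(Y)\cong H^*_{(2)}(M'/G,\omega').
\]
We have $\theta_B=p^*\theta+dd^c\rho$ with $\rho$ smooth and invariant, and $p^*\theta\le C\theta_B$. So $\omega'$ descends to an admissible metric on $Y$. The theorem now follows from Corollary~\ref{fred}.
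\end{proof}

\section{A lower bound for the K\"ahler-Einstein potential}\label{s7}

From now on, $(Y,\Delta)$ is a projective log canonical pair with $L=K_Y+\Delta$ ample, and $\theta$ is the curvature of a Fubini-Study metric on $L$. Take a dlt model of $(Y,\Delta)$, and a log resolution $X$ of that model whose exceptional divisors have discrepancy greater than $-1$. Let $\pi:X\to Y$ be the composite, and write $\pi^*L=K_X+\sum a_iE_i$ with $a_i\le1$. A \textbf{stratum} is either $X$ or a component of an intersection of divisors $E_i$ with $a_i=1$. The images of the proper strata are the log canonical centers. We identify functions on $Y$ with their pull-backs to $X$.

The metric on $L$ determines a measure $\mu=\prod|\sigma_i|^{-2a_i}dV$, where $\sigma_i$ defines $E_i$ and $dV$ is a smooth volume form on $X$. By \cite{BG}, there is a unique $\theta$-psh function $\phi$ of full Monge-Amp\`ere mass with
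\[
\MA(\phi):=(\theta+dd^c\phi)^n=e^\phi\mu.
\]
It defines a smooth K\"ahler-Einstein metric on $Y_{\mathrm{reg}}\setminus\Delta$. We will use the capacity
\[
\Capa(S)=\sup\{\MA(w)(S)\ :\ w\text{ is $\theta$-psh},\ -1\le w\le0\}.
\]
We will also use the comparison principle \cite{BEGZ}: if $u,v$ are $\theta$-psh and $u$ has full mass, then $\MA(v)(\{u<v\})\le\MA(u)(\{u<v\})$.

For $1\le j\le n$, let $Z_j$ be the union of the log canonical centers of codimension at least $j$. Let $Z_j'$ be the union of the images of the strata of codimension at least $j$. Thus $Z_1=Z_1'$ is the non-klt locus. Let $\cZ$ be the family of these $2n$ sets, repetitions included. For $Z\in\cZ$, choose sections $g_k$ of $mL$ cutting out $Z$, and put
\[
\tau_Z=C-\tfrac1m\log\sum|g_k|^2\ge4n.
\]
If $Z$ is empty, put $\tau_Z=4n$. The function $-\tau_Z$ is $\theta$-psh. By the {\L}ojasiewicz inequality, $\tau_Z$ is comparable to $1+|\log d(\cdot,Z)|$ when $Z\neq\emptyset$.

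\begin{theorem}\label{pot}
With $\psi=-\sum_{Z\in\cZ}\log\tau_Z$, the difference $\phi-\psi$ is bounded on $Y\setminus Z_1$.
\end{theorem}

Fix $y\in Y\setminus Z_1$; no constant below depends on it. Put
\[
\kappa_y=\prod_j\tau_{Z_j}(y)^{-1},\quad m_y=\prod_j\tau_{Z_j'}(y),\quad \psi_y=-\sum_{Z\in\cZ}\frac{\tau_Z}{\tau_Z(y)},\quad \nu=\frac{e^{\psi_y}\mu}{m_y}.
\]
Then $\psi(y)=\log(\kappa_y/m_y)$, $\psi_y(y)=-2n$, and $\psi_y$ is $\frac12\theta$-psh. The lower bound follows Ko{\l}odziej's method \cite{Kolo}, with an integrability estimate on logarithmic scales similar to that of Li \cite{Li}.

\begin{lemma}\label{volcap}
For every Borel set $S$, we have $\nu(S)\le C\min\big(1,\kappa_y^{-2}\Capa(S)^2\big)$.
\end{lemma}
\begin{proof}
Cover $X$ by finitely many polydiscs $\{|z_i|<1\}$, where the $z_i$ are regular functions and $\bigcup E_i$ is a union of coordinate hyperplanes. We require that the smaller polydiscs $\{|z_i|<e^{-2}\}$ still cover $X$, and that on the closure of each polydisc some section $g_0$ of a multiple of $L$ has no zero. Write $z_i=e^{-t_i+\sqrt{-1}\vartheta_i}$.

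We may assume that $S$ is compact and lies in one smaller polydisc. We may also assume that it lies in the sector $t_1\ge\dots\ge t_k$, where $z_1,\dots,z_k$ define the divisors of coefficient one. Let $W_j$ be the stratum containing $\{z_1=\dots=z_j=0\}$. Put
\[
T_j=\min\{\tau_Z(y):\pi(W_j)\subset Z\in\cZ\}\quad(j\le k),\qquad T_j=1\quad(j>k).
\]
Then $T_1\ge\dots\ge T_n$ and $\prod T_j\le m_y$. On the sector, $\tau_Z\ge ct_j$ whenever $\pi(W_j)\subset Z$. Hence, on the sector,
\begin{equation}\label{e.nu}
\nu\le C\prod_{i=1}^n T_i^{-1}e^{-ct_i/T_i}\,dt_i\,d\vartheta_i.
\end{equation}
In particular, $\nu$ has bounded mass. Let $s_i=\Lambda^{n+1-i}T_i$, with $\Lambda$ a large constant, and let $O=\{\max|t_i-s_i|\le\frac12\}$.

\medskip\noindent\textbf{Step 1:} $\Capa(O)\ge c\kappa_y$.

For $f$ regular on $Y\setminus\{g_0=0\}$, let $\val f$ be the lexicographically smallest exponent in the Taylor series of $\pi^*f$. Its first $j$ entries vanish exactly when $f$ is not identically zero on $\pi(W_j)$. The values of such $f$ span a space of dimension $\dim\pi(W_j)$. Indeed, $\val$ has rational rank $\dim W_j$ on $\bbC(W_j)$, and we can apply Abhyankar's inequality to both extensions $\bbC\subset\bbC(\pi(W_j))\subset\bbC(W_j)$.

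So we can choose $f_1,\dots,f_n$ with leading coefficient $1$ and linearly independent values $\alpha_i$, such that the first $j$ entries of $\alpha_i$ vanish when $i>\codim\pi(W_j)$. Put $\lambda_i=\langle\alpha_i,s\rangle\ge1$. If $j\le k$ is the first index with $i\le\codim\pi(W_j)$, then $\lambda_i\le CT_j\le C\tau_{Z_i}(y)$. If there is no such index, then $\lambda_i\le C$. Hence $\prod\lambda_i\le C/\kappa_y$.

Since $s_i\ge\Lambda s_{i+1}$ and $s_n\ge\Lambda$, we have $f_i=z^{\alpha_i}(1+o(1))$ on $\{\max|t_i-s_i|<1\}$ as $\Lambda\to\infty$, uniformly in $y$. In logarithmic coordinates, $f=(f_1,\dots,f_n)$ is thus a small perturbation of an invertible linear map. For $\Lambda$ large, it is a local biholomorphism on the interior of $O$, whose image contains the torus $\{|\zeta_i|=e^{-\lambda_i}\}$.

Replacing $g_0$ by a power, write $f_i=g_i/g_0$ with $g_i\in H^0(Y,mL)$. The function
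\[
w=\tfrac2m\max\Big(-C,\ \log|g_0|+\max\big(0,\max_i(1+\lambda_i^{-1}\log|f_i|)\big)\Big)
\]
is $\theta$-psh and uniformly bounded. For $C$ large, $\MA(w)$ is on $O$ the pull-back by $f$ of an invariant measure of mass $c/\prod\lambda_i$ on that torus. This proves Step 1.

\medskip\noindent\textbf{Step 2:} If $w\le0$ is $\theta$-psh and $\sup_Ow\ge-2$, then $\int|w|^{2n}d\nu\le C$ over the sector.

Adding a bounded potential of $\theta$, we may assume that $w$ is negative and psh on the polydisc, with $\sup_Ow\ge-C$. The function $q(t)=-\sup_\vartheta w$ is concave and non-negative on the positive orthant, and $q(s')\le C$ for some $s'$ within $\frac12$ of $s$. Concavity gives $q(t)\le C(1+\sum t_i/T_i)$. By the compactness of normalized families of psh functions, the $L^{2n}(dt\,d\vartheta)$ norm of $w$ on $\{\max|t_i'-t_i|\le\frac12\}$ is at most $Cq(t)$. We conclude by summing with \eqref{e.nu}.

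\medskip\noindent\textbf{Step 3:} Conclusion.

We may assume that $0<2\Capa(S)<\Capa(O)$. Define $A>1$ by $2A^n\Capa(S)=\Capa(O)$. Let $h$ be the regularized upper envelope of the $\theta$-psh functions that are at most $0$ on $X$ and at most $-A$ on $S$. Then $h=-A$ almost everywhere on $S$, and $\MA(h)$ vanishes on $\{h<0\}\setminus S$ by balayage. So $\MA(h)(\{h<0\})\le A^n\Capa(S)$.

Suppose that $h<-2$ on $O$. For every $\theta$-psh $w$ with $-1\le w\le0$, we have $O\subset\{h<w-1\}\subset\{h<0\}$. The comparison principle then gives $\Capa(O)\le\frac12\Capa(O)$, which is absurd. Thus Step 2 applies to $h$ and gives $\nu(S)\le CA^{-2n}$. The result follows from Step 1.
\end{proof}

\begin{proposition}\label{lower}
We have $\phi\ge\psi-C$.
\end{proposition}
\begin{proof}
Let $S_s=\{\phi<\psi_y+\psi(y)-s\}$ and $H(s)=\Capa(S_s)/\kappa_y$. Let $0<\epsilon\le\frac12$, and let $w$ be $\theta$-psh with $-1\le w\le0$. The comparison principle for $\phi$ and $\psi_y+\psi(y)-s+\epsilon w$ gives
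\[
\epsilon^n\MA(w)(S_{s+\epsilon})\le\MA(\phi)(S_s)\le e^{-s}\kappa_y\,\nu(S_s).
\]
By Lemma~\ref{volcap}, $\epsilon^nH(s+\epsilon)\le Ce^{-s}\min(1,H(s)^2)$. So $H(s_0)$ is small for a uniform $s_0$, and iterating with $\epsilon=2^{-i}$ gives $H(s_0+1)=0$. Hence $\phi\ge\psi_y+\psi(y)-C$ almost everywhere, and so everywhere. It remains to evaluate at $y$.
\end{proof}

\section{An upper bound for the K\"ahler-Einstein potential}\label{s8}

The equation controls $\phi$ from above only where $\mu$ is large. To reach such a region from an arbitrary point, we move along the fibres of $\pi$ with a Harnack inequality, which plays the role of Izumi's theorem \cite{Iz}. We first record what is needed from birational geometry.

\begin{lemma}\label{link}
Let $W$ be a stratum, and let $F$ be a connected component of $W\cap\pi^{-1}(y)$ meeting no smaller stratum. If $W'$ is a stratum with $y\in\pi(W')$, then $\pi(W)\subset\pi(W')$ and $\codim W'\le\codim W$.
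\end{lemma}
\begin{proof}
The case $W=X$ is clear, since $\pi$ has connected fibres. The proper strata map birationally onto the log canonical centers of the dlt model, which are normal. So we may work on that model. After an \'etale base change at $y$, we may assume that $F$ is the whole fibre of $W$. Then $W$ is minimal among the centers whose image contains $y$. By Koll\'ar's theorem \cite[Theorem~10]{Kol}, $W'$ contains a center that is $\bbP^1$-linked to $W$. Such a center has the same dimension and the same image as $W$.
\end{proof}

\begin{lemma}\label{osc}
Let $F\subset\bbP^N$ be a connected algebraic set whose components have total degree at most $d$. Let $v$ be continuous on $F$ and $\omega_{\mathrm{FS}}$-psh on each component. Suppose that $R\ge1$, and that $|v(x)-v(x')|\le R$ whenever $d(x,x')\le e^{-R}$. Then the oscillation of $v$ is at most $C(N,d)R$.
\end{lemma}
\begin{proof}
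We may assume that $F$ is irreducible, of dimension $e\ge1$. By compactness of the Chow variety, there is a finite linear projection $q:F\to\bbP^e$ whose center is at distance at least $c(N,d)$ from $F$. Adding a uniformly Lipschitz function, we may assume that $v$ is $q^*\omega_{\mathrm{FS}}$-psh.

In affine charts, symmetric polynomials in the points of the cycle $q^{-1}(\zeta)$ are bounded holomorphic functions of $\zeta$, hence uniformly Lipschitz. Finitely many of them separate cycles. By the {\L}ojasiewicz inequality, $q^{-1}(\zeta)$ is therefore uniformly H\"older continuous in $\zeta$.

Let $v_1(\zeta)\ge v_2(\zeta)\ge\cdots$ be the values of $v$ on $q^{-1}(\zeta)$. The sum $v_1+\dots+v_l$ is continuous and $l\omega_{\mathrm{FS}}$-psh, being a maximum of sums over $l$ sheets. Its oscillation on balls of radius $e^{-CR}$ is at most $CR$. On $\bbP^e$, the supremum of an $\omega_{\mathrm{FS}}$-psh function over a ball of radius $r<1$ is within $C(1+|\log r|)$ of its global supremum. So these sums, and hence all the $v_l$, have oscillation at most $CR$. The interval $v(F)$ is thus covered by at most $d$ intervals of length $CR$.
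\end{proof}

Let $W$ be a stratum which is a component of $\{\sigma_1=\dots=\sigma_j=0\}$. For $w\in W$ and $t=(t_1\ge\dots\ge t_{j+1})$, put
\[
P(w,t)=\{x\in X\ :\ |\sigma_i(x)|\le e^{-t_i}\text{ for }i\le j,\ \ d(x,w)\le e^{-t_{j+1}}\}.
\]

\begin{lemma}\label{harnack}
Let $F$ be a connected component of a fibre of $\pi|_W$, and let $t_{j+1}$ be large. Suppose that $u$ is $\theta$-psh and that $u\le-1$ on $P(w,t/4)$ for all $w\in F$. Then
\[
\sup_{P(w',t)}u\ge C\sup_{P(w,2t)}u\qquad\text{for all }w,w'\in F,
\]
with $C$ independent of $F$, $t$ and $u$.
\end{lemma}
\begin{proof}
Adding a potential of $\theta$ near the point $\pi(F)$, with values in $[-1,0]$, we may assume that $u$ is psh. Write $T=t_{j+1}$. Cover $W$ by finitely many charts $U_\alpha$ of $X$, with coordinates $(z_1,\dots,z_j,z')$ such that $z_i$ defines $\{\sigma_i=0\}$. For $w\in W\cap U_\alpha$ within $e^{-2T}$ of $F$, let
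\[
m_\alpha(w,\lambda)=\sup\{u:\ |z_i|\le e^{-\lambda t_i}\ (i\le j),\ |z'-z'(w)|\le e^{-\lambda T}\}.
\]
For $\lambda\ge\frac12$, this function is negative, psh in $w$, and convex and decreasing in $\lambda$. Hence $\log(-m_\alpha)$ is $4$-Lipschitz in $\lambda\ge\frac34$.

For $\lambda\le 3$, the sets defining $m_\alpha$ in different charts and the sets $P(w,\lambda t)$ are nested, up to changing $\lambda$ by $C/T$. For $\lambda=1$, the same is true if $w$ is moved by at most $e^{-2T}$. So the continuous psh functions $v_\alpha=-\log(-m_\alpha(\cdot,1))$ agree up to $C/T$ on overlaps, and vary by at most $C/T$ on balls of radius $e^{-2T}$.

We patch them as in \cite{BK}. Let $\chi_\alpha\le0$ be smooth, equal to $-1$ near $\pa U_\alpha$ and to $0$ on smaller charts that still cover $W$. For $C'$ large, $v=\max_\alpha(v_\alpha+C'\chi_\alpha/T)$ is continuous and $CT^{-1}\omega_{\mathrm{FS}}$-psh near $F$, for a fixed projective embedding of $W$. The fibres of $\pi|_W$ have bounded degree. Lemma~\ref{osc}, applied to $cTv$ with $R=2T$, shows that $v$ has bounded oscillation on $F$. The result follows.
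\end{proof}

For $T=(T_Z)\in(0,\infty)^{\cZ}$, let $\Omega(T)=\{\tau_Z>T_Z\text{ for all }Z\in\cZ\}$. Write $\tau(y)=(\tau_Z(y))_{Z\in\cZ}$.

\begin{lemma}\label{descent}
There are $\Lambda,C\ge1$ with the following property. Let $y\in Y\setminus Z_1$, and let $u$ be $\theta$-psh with $u\le-1$ on $\Omega=\Omega(\tau(y)/\Lambda)$. Then there is a set $Q\subset\pi^{-1}(\Omega)$ with $m_y/C\le\mu(Q)<\infty$, on which the $\mu$-average of $u$ is at least $Cu(y)$.
\end{lemma}
\begin{proof}
For a stratum $W$, let $R(W)$ be the union of those connected components of fibres of $\pi|_W$ which meet a smaller stratum. By Stein factorization, it is a closed algebraic set. Fix a large constant $t_*$. Start from $W_0=X$, $w_0\in\pi^{-1}(y)$ and $t_0=\infty$. Given $w_j\in W_j$, set
\[
t_{j+1}=\min\big(t_j,-\log d(w_j,R(W_j))\big).
\]
If $R(W_j)$ is empty or $t_{j+1}<t_*$, stop and put $k=j$. Otherwise, let $x_j\in R(W_j)$ be nearest to $w_j$, and let $F_j$ be the fibre component through $x_j$. Choose $w_{j+1}\in F_j$ on a stratum $W_{j+1}\subset W_j$ of codimension $j+1$. We number the divisors so that $\sigma_1,\dots,\sigma_j$ vanish on $W_j$. Note that $d(y,\pi(w_j))\le Ce^{-t_j}$.

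Let $Z\in\cZ$. Suppose that $\pi(W_j)\not\subset Z$, or that $Z=Z_i'$ with $j<i$. By Lemma~\ref{link}, $W_j\cap\pi^{-1}(Z)\subset R(W_j)$. The {\L}ojasiewicz inequality then gives
\[
-\log d(w_j,R(W_j))\ge c\,\tau_Z(\pi(w_j))-C\ge c\min(\tau_Z(y),t_j)-C.
\]
The assumption on $j$ is inherited by smaller indices, so by induction
\begin{equation}\label{e.depth}
\max(t_{j+1},t_*)\ge c\,\tau_Z(y).
\end{equation}
Taking $Z=Z_i'$ shows that $t_1\cdots t_k\ge cm_y$.

Write $t^j=(t_1,\dots,t_{j+1})$. For a fixed $\lambda>0$ and $\Lambda$ large, the sets $P(w,\lambda t^j)$ with $w\in F_j$ lie over $\Omega$. To see this, fix $Z$. If $\pi(W_i)\subset Z$ for some least $i\le j$, these sets lie within $Ce^{-\lambda t_i}$ of $W_i$, and $t_i\ge c\tau_Z(y)$ by \eqref{e.depth}. Otherwise, their images lie within $Ce^{-\lambda t_{j+1}}$ of $y$, and $t_{j+1}\ge c\tau_Z(y)$.

Let $\lambda_j=8^{-j}$. We claim that for each $j\le k$ there is $x\in X$ with
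\[
u(x)\ge Cu(y),\qquad |\sigma_i(x)|\le e^{-\lambda_jt_i}\ (i\le j),\qquad d(x,w_j)\le e^{-\lambda_jt_j}.
\]
For $j=0$, take $x=w_0$. If $x$ is such a point and $j<k$, then $x\in P(x_j,\lambda_jt^j/2)$ because $t_*$ is large. Lemma~\ref{harnack} gives a point of $P(w_{j+1},\lambda_jt^j/4)$ at which $u\ge Cu(y)$. This point satisfies the claim for $j+1$.

Take $x$ for $j=k$, and a chart as in Lemma~\ref{volcap} whose smaller polydisc contains $x$. Number its coordinates so that $z_i$ defines $\{\sigma_i=0\}$ for $i\le k$. Let
\[
Q=\{\tfrac14\lambda_kt_i\le-\log|z_i|\le\tfrac12\lambda_kt_i\ (i\le k),\ \ \tfrac12\le-\log|z_i|\le1\ (i>k)\}.
\]
The polydisc spanned by $Q$ lies over $\Omega$. Indeed, if some $\pi(W_i)$ is contained in $Z$, we argue as above. If not, then $\tau_Z(y)\le C$ by \eqref{e.depth}, and the condition is vacuous for $\Lambda$ large.

On $Q$, $\mu$ is comparable to Lebesgue measure in logarithmic coordinates, so $\mu(Q)$ is comparable to $t_1\cdots t_k$. For each torus $\{|z_i|=r_i\}$ in $Q$, we have $|z_i(x)|\le r_i/e$. The Poisson inequality then bounds the average of $u$ on this torus from below by $Cu(x)$.
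\end{proof}

\begin{lemma}\label{mass}
Let $s\in\bbR$ and $b=1+(\sup_{\Omega(T)}\phi-s)^+$. Then
\[
\MA(\phi)\big(\Omega(2T)\cap\{\phi>s\}\big)\le Cb^n\prod_jT_{Z_j}^{-1}.
\]
\end{lemma}
\begin{proof}
Let $w_0$ be the maximum of the functions $2-\tau_Z/T_Z$ over the $Z$ with $T_Z\ge1$, or $-1$ if there are none. It is $\theta$-psh, at least $1$ outside $\Omega(T)$, and negative on $\Omega(2T)$. Let $w=\max(w_0,(\phi-s)^+/b)$ on $\Omega(T)$ and $w=w_0$ elsewhere. Then $w$ is $\theta$-psh with $0\le w\le2$, and $\MA(w)\ge b^{-n}\MA(\phi)$ on the set in question. It remains to show that $\Capa(\Omega(2T))\le C\prod T_{Z_j}^{-1}$.

Since $\codim Z_j\ge j$, we can choose successively sections $g_1,\dots,g_n,g_0$ of a multiple of $L$, with no common zero, such that $g_j$ vanishes on $Z_j$. They define a finite map $g:Y\to\bbP^n$. On $\Omega(2T)$, we have $|g_j|\le Ce^{-cT_{Z_j}}\max_i|g_i|$.

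Summing test functions over the fibres of $g$ shows that $\Capa(g^{-1}S)\le C\Capa_{\bbP^n}(S)$. Now $g(\Omega(2T))$ is covered by one polydisc in each standard chart, with radii $\min(1,Ce^{-cT_{Z_j}})$ in the directions $j\ge1$. The chart $g_j\neq0$ with $j\ge1$ is needed only if $T_{Z_j}\le C$. Finally, a polydisc of radii $r_i\le1$ has capacity at most $C\prod(1+|\log r_i|)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pot}]
Put $\ell(T)=\sum_Z\log T_Z$, $S(T)=\sup_{\Omega(T)}\phi$ and $J(T)=S(T)+\ell(T)$. Suppose that $\Omega(T)\ne\emptyset$, and choose $y\in\Omega(T)\setminus Z_1$ with $\phi(y)\ge S(T)-1$. Let $T'=T/(2\Lambda)$. Lemma~\ref{descent}, applied to $u=\phi-S(T')-1$, gives a set $Q$ over $\Omega(2T')$ with $\mu(Q)\ge c\prod T_{Z_j'}$. On it, the average of $\phi$ is at least
\[
S(T')-C_1\big(S(T')-S(T)+2\big),
\]
where $C_1\ge1$ is a uniform constant.

On the other hand, split $Q$ according to whether $\phi>-\ell(T)$. The equation $\MA(\phi)=e^\phi\mu$ and Lemma~\ref{mass} give
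\[
\frac1{\mu(Q)}\int_Qe^\phi d\mu\le C\big(1+J(T')^+\big)^ne^{-\ell(T)}.
\]
By Jensen's inequality,
\[
C_1J(T)\le(C_1-1)J(T')+n\log\big(1+J(T')^+\big)+C.
\]
Hence $J(T)\le(1-c)J(T/(2\Lambda))^++C$. Since $\phi$ is bounded above, $J(T/(2\Lambda)^i)$ is negative for $i$ large. Iterating, we obtain $J\le C$. Taking $T=\tau(y)/2$ for an arbitrary $y\notin Z_1$ gives $\phi\le\psi+C$. The other inequality is Proposition~\ref{lower}.
\end{proof}

\section{Admissibility of the K\"ahler-Einstein metric}\label{s9}

\begin{proof}[Proof of Theorem~\ref{C}]
We first check that $\omega$ is the metric of \cite{BG}. Write $\omega^n=e^{\phi'}\mu$ on $M$, so that $\omega=\theta+dd^c\phi'$. As $\omega$ is complete, Yau's Schwarz lemma for volume forms \cite{Yau} gives $\phi\le\phi'$. The same lemma on $\bbD^*\times\bbD^{n-1}$ shows that $\phi'$ is bounded above near general points of $\Delta$. Since $Y$ is normal, $\phi'$ extends to a $\theta$-psh function on $Y$. Hence $\int e^{\phi'}\mu\le\int\theta^n=\int e^\phi\mu$, and $\phi'=\phi$.

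By Theorem~\ref{pot}, $\phi$ tends to $-\infty$ at $Y\setminus M=Z_1$. It remains to bound $\tr_\omega\theta$ and $|d\phi|_\omega$. Write $\Box=\tr_\omega dd^c$.

The function $\psi$ is $\frac12\theta$-psh, so $\Box(\psi-\phi)\ge\frac12\tr_\omega\theta-n$. The Chern-Lu inequality gives $\Box\log\tr_\omega\theta\ge-C-C\tr_\omega\theta$. For $A$ large, the function $f=e^{A(\psi-\phi)}\tr_\omega\theta$ therefore satisfies $\Box\log f\ge cf-C$, where we used that $\psi-\phi$ is bounded. By the maximum principle of Cheng and Yau \cite{CY}, $f$ is bounded. Thus $\theta\le C\omega$.

It follows that $|\Box\phi|\le C$ and $\Box\tau_Z\le C\le C\tau_Z$. Fix $x\in M$, and let $l_Z$ be the infimum of $\log\tau_Z$ over the geodesic ball $B(x,2)$. Since the Ricci curvature is bounded below, the weak Harnack and mean value inequalities hold uniformly on such balls \cite{SC}. The first shows that the average of $\log\tau_Z-l_Z$ over $B(x,2)$ is bounded. By Theorem~\ref{pot}, so is the average of $|\phi+\sum_Zl_Z|$. The second then shows that $\phi+\sum_Zl_Z$ is bounded on $B(x,1)$.

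Since $\theta\le C\omega$, there is a uniform radius $r$ such that $\theta$ has a potential $\rho$ on $B(x,r)$ with $\rho$ and $|d\rho|_\omega$ bounded. The function $\phi+\rho$ has bounded oscillation there, and $\Box(\phi+\rho)=n$. Subtracting a multiple of $s^2$ makes it harmonic on $B(x,r)\times\bbR_s$. The gradient estimate of \cite{CY} gives $|d\phi|_\omega(x)\le C$.
\end{proof}

Theorem~\ref{A} now follows from Theorems~\ref{B} and \ref{C}.

\end{document}
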